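\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}[subsection]{Theorem}
\newtheorem{Cor}[subsection]{Corollary}
\newtheorem{Lem}[subsection]{Lemma}
\newtheorem{Prop}[subsection]{Proposition}
\numberwithin{equation}{section}

\newcommand\A{\mathbb A}
\newcommand\hA{\widehat{\mathbb A}}
\newcommand\PP{\mathbb P}
\newcommand\CC{\mathbb C}
\newcommand\QQ{\mathbb Q}
\newcommand\ZZ{\mathbb Z}
\newcommand\FF{\mathbb F}
\newcommand\TT{\mathbb T}
\newcommand\Gm{\mathbb G_m}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cH{\mathcal H}
\newcommand\cI{\mathcal I}
\newcommand\cM{\mathcal M}
\newcommand\cO{\mathcal O}
\newcommand\cU{\mathcal U}
\newcommand\cV{\mathcal V}
\newcommand\cX{\mathcal X}
\newcommand\cY{\mathcal Y}
\newcommand\fS{\mathfrak S}
\newcommand\eps{\varepsilon}
\newcommand\Gad{G_{\mathrm{ad}}}
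\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\IH}{IH}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\CT}{CT}

\begin{document}

\title[Instantons on quotient surface singularities]{Instantons on quotient surface singularities: transversal slices and parity of intersection cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Braverman and Finkelberg proposed the Uhlenbeck spaces of $G$-instantons on $\A^2/\Gamma_k$, with $\Gamma_k\subset\SL(2)$ cyclic, as transversal slices in the double affine Grassmannian. One assertion of their main conjecture is that the IC stalks of these spaces live in even degrees. We prove this assertion for every simply connected almost simple $G$, with $\Gamma_k$ replaced by an arbitrary finite subgroup of $\GL(2)$. The subgroup may be nonabelian and may contain reflections. We show that all stalks are pure of Tate type, and that the transversal slices to the strata are products of spaces of the same kind.

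The main step is a theorem on equivariant rational curves in flag varieties. Its proof combines Eisenstein series with the antipodal map of $\PP^1$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Instantons and the double affine Grassmannian}
Let $G$ be a simply connected almost simple group over $\CC$, with adjoint group $\Gad$. Let $\Bun^a_G(\A^2)$ be the smooth variety of $G$-bundles on $\PP^2$ with $c_2=a$ which are \emph{framed}, that is, trivialized along the line $\ell_\infty$ at infinity. It is open in the Uhlenbeck space $\cU^a_G(\A^2)$ of \cite{BFG}. A point of this space is a pair $(\cF,Z)$, where $\cF\in\Bun_G^{a-b}(\A^2)$ and the \emph{defect} $Z$ is an effective $0$-cycle of degree $b$ on $\A^2$. The group $\Gad\times\GL(2)$ acts, and the dilations of $\A^2$ contract the space to its \emph{vertex} $0^a$. We always replace $\cU^a_G(\A^2)$ by its normalization, which is homeomorphic to it (see \ref{SS:bubble}).

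Braverman and Finkelberg \cite{BF} consider the fixed points of the cyclic group $\Gamma_k\subset\SL(2)$. They argue that the closures of the fixed components are transversal slices in the affine Grassmannian of the affine Kac--Moody group of $G$. Their main conjecture \cite[Conjecture 4.14]{BF} predicts that the IC stalk at the vertex is concentrated in even degrees, and that it is a graded version of a weight space for the dual affine group. Evenness is obtained there for $k=1$, for $k\gg0$, and for $G=\SL(N)$.

\subsection{Other quotient singularities}
Let now $\Gamma\subset\GL(2)$ be any finite subgroup and let $\mu:\Gamma\to\Gad$ be a homomorphism. We identify $\Gamma$ with the graph of $\mu$. We call $\mu$ \emph{admissible} if, for every line $L\subset\A^2$ through the origin, the stabilizer $\Gamma_L$ is mapped into a torus of $\Gad$. This is automatic in two cases:

\smallskip
1) $\mu$ lifts to $G$, as in \cite{BF}. Indeed, $\Gamma_L$ is abelian with two generators, and centralizers of semisimple elements of $G$ are connected.

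2) $\Gamma$ acts freely on $\A^2\setminus0$. Then every $\Gamma_L$ is cyclic.

\smallskip\noindent
Put $\Bun^a_{G,\mu}(\A^2/\Gamma)=\Bun^a_G(\A^2)^\Gamma$, and let $\cU^a_{G,\mu}(\A^2/\Gamma)$ be its closure in $\cU^a_G(\A^2)$. We normalize IC complexes to be $\QQ$ in degree $0$ on the smooth locus. A graded mixed Hodge structure $V$ will be called \emph{even} if $V^{2i+1}=0$ and $V^{2i}$ is a sum of copies of $\QQ(-i)$, for all $i$. Our main result is the following.

\begin{Thm}\label{T:main}
Let $\Gamma\subset\GL(2)$ be finite and let $\mu$ be admissible. Let $M$ be a connected component of $\Bun^a_{G,\mu}(\A^2/\Gamma)$, with closure $\overline M$ in $\cU^a_G(\A^2)$. Then $\IH^*(\overline M)$ and all the stalks of $\IC(\overline M)$ are even.
\end{Thm}

The second result says that, for any $\Gamma$, these spaces fit together as transversal slices should.

\begin{Thm}\label{T:slice}
Let $\mu$ be admissible and let $(\cF,Z)\in\cU^a_G(\A^2)$ be $\Gamma$-fixed, with $\deg Z=b$. Let $z_1,\dots,z_r$ represent the $\Gamma$-orbits in the support of $Z$. Let $b_i$ be the multiplicity of $z_i$, let $\Gamma_i$ be its stabilizer, and let $\nu_i:\Gamma_i\to\Gad$ be the action on the fiber of $\cF$ at $z_i$. Then each $\nu_i$ is admissible, and the analytic germ of $\cU^a_{G,\mu}(\A^2/\Gamma)$ at $(\cF,Z)$ is isomorphic to the germ of
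$$
\Bun^{a-b}_{G,\mu}(\A^2/\Gamma)\times\prod_{i=1}^r\cU^{b_i}_{G,\nu_i}(\A^2/\Gamma_i)
$$
at $(\cF,0^{b_1},\dots,0^{b_r})$. In particular, one germ is empty if and only if the other is.
\end{Thm}

For $\Gamma=\Gamma_k$ the dimension of $M$ is even by \cite[Theorem 4.8]{BF}. So Theorem~\ref{T:main} contains the parity assertion of \cite[Conjecture 4.14]{BF} for all $G$ and $k$, without the connectedness conjecture assumed there.

We do not obtain a formula for the even Betti numbers. For nonabelian $\Gamma$ and general $G$ we know no candidate for the weight spaces which appear in the other assertion of that conjecture.

\subsection{Earlier work}
For trivial $\Gamma$ the stalks were computed in \cite{BFG}. For $G=\SL(N)$ and $\Gamma\subset\SL(2)$ the spaces are quiver varieties, and parity follows from Nakajima's results on their resolutions \cite{Na2}; see also Kaledin's theorem on symplectic resolutions \cite{Kal}. No such resolution is available for general $G$, and for $\Gamma\not\subset\SL(2)$ the spaces need not be symplectic. Austin \cite{Au} studied $\mathrm{SO}(3)$-instantons for general cyclic groups, and Henderson \cite{He} studied the fixed points of the normalizer of a torus in $\SL(2)$.

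On the Kac--Moody side, Slofstra \cite{Sl} corrected the filtration used in the conjecture of \cite{BF}. Bouthier and Vasserot \cite{BV} give a geometric Satake equivalence for affine Kac--Moody groups. Double affine Kazhdan--Lusztig polynomials are studied in \cite{Mu,HP}. These works do not concern nonabelian $\Gamma$.

\subsection{The idea of the proof}
If $\Gamma$ is diagonal, the fixed components can be analyzed by an induction on maps from $\PP^1$ to the affine flag variety. It uses the $\PP^1$-bundles behind the functional equation in Kapranov's paper \cite{Kap}. Parity then follows from the duality argument of Kazhdan and Lusztig \cite{KL}.

A nonabelian $\Gamma$ preserves no direction in $\A^2$, and the centralizer of $\mu$ may be finite. So we blow up the origin and localize with respect to dilations, in the spirit of Nakajima and Yoshioka \cite{NY}. On the blowup all stabilizers are diagonalizable. The bundles fixed by dilations are equivariant maps from $\PP^1$ to flag varieties.

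Let $M$ be a space of such maps and let $Z$ be the centralizer of $\mu$. Eisenstein series do not directly count the points of $M$. They do count the points of $(M\times M')/Z$, where $M'$ is a second such space. This is modeled on the use of orthogonality relations for Green functions \cite[\S24]{Lu}. We take for $M'$ the image of $M$ under the antipodal map of $\PP^1$ combined with a compact conjugation of the group. The extreme Hodge terms of the quotient are then sums of squares. They cannot cancel, and this forces the Hodge polynomial of $M$ to be of Tate type.

\subsection{Contents}
Section~\ref{S:basic} collects what we need about Uhlenbeck spaces. In Section~\ref{S:glue} we construct local product decompositions and prove Theorem~\ref{T:slice}. Section~\ref{S:diag} treats diagonal groups. Section~\ref{S:curves} deals with rational curves and uses no instantons. Theorem~\ref{T:main} is proved in Section~\ref{S:general}.

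\section{Basic results about Uhlenbeck spaces}\label{S:basic}

\subsection{Hodge polynomials}\label{SS:hodge}
We use mixed Hodge modules \cite{Sa}. For a reducible variety, $\IC$ means the direct sum over the irreducible components. For a complex $K$ on $X$ put
$$
E(X,K)=\sum_{i,r,s}(-1)^i\,h^{r,s}\big(H^i_c(X,K)\big)\,u^rv^s,\qquad E(X)=E(X,\QQ).
$$
A polynomial is \emph{Tate} if it depends only on $uv$. A variety is \emph{Tate} if the polynomial $E$ of each of its connected components is Tate. A finite disjoint union of locally closed Tate subvarieties is Tate. We need two standard facts about a $\Gm$-equivariant complex $K$.

\smallskip
a) Suppose that $\Gm$ contracts an affine $X$ to a point and that $K$ is pure of weight $0$. Then $H^*(X,K)$ is the stalk and $H^*_c(X,K)$ is the costalk at this point. Consequently both are pure of weight $i$ in degree $i$.

b) We have $E(X,K)\equiv E(X^{\Gm},K)$ modulo $uv-1$. Indeed, $X\setminus X^{\Gm}$ is a finite union of pieces $(\Gm/A)\times Y$ with $A$ finite, and such a piece contributes $(uv-1)E(Y,K^A)$.

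\subsection{The case of $\SL(N)$}\label{SS:sln}
Let $S$ be $\A^2$ or its blowup $\hA^2$ at the origin, and put $\mathbf S=S\cup\ell_\infty$. Let $\cM^n(S)$ be the smooth moduli space of framed torsion-free sheaves on $\mathbf S$ of rank $N\ge2$ with $c_1=0$ and $c_2=n$. We use the following facts from \cite[Chapters 2, 3]{Na1}, \cite[\S\S2, 3]{NY} and \cite{BMT}.

\smallskip
a) There is a projective birational morphism from $\cM^n(S)$ to a normal variety $\cU^n_{\SL(N)}(S)$. Two sheaves $\cV$ have the same image exactly when they have the same framed double dual $\cV^{\vee\vee}$ and the same cycle $[\cV^{\vee\vee}/\cV]$.

b) The variety $\cU^n_{\SL(N)}(\A^2)$ is affine and is contracted to a point by dilations. There is an equivariant projective morphism $\cM^n(\hA^2)\to\cU^n_{\SL(N)}(\A^2)$ which takes the pullback of a bundle on $\PP^2$ to that bundle.

\smallskip\noindent
Since its target is affine, the last morphism factors through a proper morphism
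\begin{equation}\label{E:pi}
\pi:\cU^n_{\SL(N)}(\hA^2)\longrightarrow\cU^n_{\SL(N)}(\A^2).
\end{equation}

\subsection{General $G$}
Fix an embedding $G\subset\SL(N)$, of Dynkin index $\kappa$. Then $G$ is the stabilizer of a tensor with closed orbit, and a reduction of a vector bundle to $G$ is a tensor field with values in this orbit. A section of a framed vector bundle which vanishes on $\ell_\infty$ is zero, as one sees on a general line. So the smooth variety $\Bun^a_G(S)$ of framed $G$-bundles injects into $\cU^{\kappa a}_{\SL(N)}(S)$.

Let $\overline{\Bun}{}^a_G(S)$ be the closure of the image and let $\cU^a_G(S)$ be its normalization. For $S=\A^2$ this closure is the Uhlenbeck space of \cite[\S\S5--7]{BFG}, up to a finite bijective morphism, and it is irreducible.

Put $\Delta=\operatorname{Spec}\CC[[t]]$. A \emph{degeneration} is a framed $G$-bundle on the complement in $\mathbf S\times\Delta$ of a finite subset of $S\times0$.

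\begin{Lem}\label{L:limit}
The arcs in $\overline{\Bun}{}^a_G(S)$ with generic point in $\Bun^a_G(S)$ are those given by degenerations. The limit of a degeneration is $(\cF,\kappa Z)$, where $\cF$ is the $G$-bundle extending the special fiber. The multiplicity of the cycle $\kappa Z$ at a point $z$ depends only on the germ of the degeneration at $(z,0)$.
\end{Lem}

\begin{proof}
Given a degeneration, extend its vector bundle to a reflexive sheaf. This sheaf is flat over $\Delta$ and its special fiber is torsion-free. So it defines an arc in $\cM^{\kappa a}(S)$, and \ref{SS:sln}a) gives the limit.

Conversely, lift a given arc to $\cM^{\kappa a}(S)$. We get a sheaf which is locally free off finitely many points. The tensor field defining the reduction to $G$ has no pole along $t=0$. Otherwise its leading coefficient would be a nonzero section of a framed bundle vanishing on $\ell_\infty$. Since the orbit is closed, the reduction extends.
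\end{proof}

We call $\cF$ the bundle and $Z$ the defect of the limit, and of any point of $\cU^a_G(S)$ over it.

\section{The main construction}\label{S:glue}

The factorization property of \cite{BFG} splits off a defect which lies on a non-jumping line. But all lines through the defect may be jumping. We get around this by modifying the bundle at infinity.

\subsection{Modification at infinity}
Choose linear coordinates $x_1,x_2$ on $\A^2$. Put $y=x_2$, and put $x=x_1$ if $S=\A^2$ and $x=x_1/x_2$ if $S=\hA^2$. Compactify $S$ as $\PP^1_x\times\PP^1_y$ in the first case, and as the blowup of this surface at $(\infty,0)$ in the second. The boundary consists of $\Sigma=\{y=\infty\}$ and the proper transform $\Sigma'$ of $\{x=\infty\}$. A framed bundle is the same as a bundle on this surface trivialized along $\Sigma\cup\Sigma'$.

A framed bundle $\cF$ is trivial on the fibers of $y$ near $\Sigma$. So the trivialization along $\Sigma'$ extends uniquely to a neighborhood of $\Sigma$. Fix a maximal torus $T\subset G$ and a cocharacter $\eps$ of $T$. Let $\cF^\eps$ be the bundle which equals $\cF$ off $\Sigma$, and for which this trivialization multiplied by $y^\eps$ is a frame near $\Sigma$.

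Along $\Sigma\cup\Sigma'$ the bundle $\cF^\eps$ is identified with the modification of the trivial bundle. Conversely, a bundle with such an identification is trivial on $\Sigma$, so the identification extends uniquely to a neighborhood of $\Sigma$. Such a bundle is therefore $\cF^\eps$ for a unique $\cF$.

The translates of the big cell by the elements $y^\eps$ cover $G((y^{-1}))/G[y]$, by the Birkhoff decomposition. Hence, given $\cF$ and $c\neq\infty$, there is an $\eps$ such that $\cF^\eps$ is trivial on the line $x=c$.

Suppose that $\cF^\eps$ is trivial on the general fiber of $x$. Let $J_\eps(\cF)$ be its divisor of jumping lines. It is the divisor on $\PP^1_x$ defined by the determinant of $Rx_*\cV^\eps(-\Sigma)$, where $\cV$ is the associated vector bundle, and it has degree $\kappa c_2(\cF)$. The same definition gives a morphism on an open subset of $\cM^{\kappa a}(S)$, with
$$
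J_\eps(\cV)=J_\eps(\cV^{\vee\vee})+x_*[\cV^{\vee\vee}/\cV].
$$
By \ref{SS:sln}a) it descends to the Uhlenbeck space. We obtain a morphism $J_\eps$ on an open subset $\cU^a_G(S)_\eps\subset\cU^a_G(S)$. For $S=\A^2$ the morphism $J_0$ is defined everywhere.

Let $\TT$ be the product of the image of $T$ in $\Gad$ with the diagonal torus of $\GL(2)$.

\begin{Prop}\label{P:glue}
Consider the following two spaces:

\smallskip
$X_1$, the space of pairs $(p',p'')\in\bigsqcup_b\cU^{a-b}_G(S)_\eps\times\cU^b_G(\A^2_{x,y})$ such that $J_\eps(p')$ and $J_0(p'')$ are disjoint;

$X_2$, the space of pairs $(p,D)$, where $p\in\cU^a_G(S)_\eps$ and $D\le J_\eps(p)$ is an effective divisor on $\A^1$ disjoint from $J_\eps(p)-D$.

\smallskip\noindent
Then $X_2$ is \'etale over $\cU^a_G(S)$, and there is an isomorphism $X_1\simeq X_2$ with $D=J_0(p'')$ and with the following properties.
\begin{enumerate}
\item The defect of $p$ is the sum of the defects of $p'$ and $p''$.
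\item On $S$, the bundle of $p$ is identified with that of $p''$ near $x^{-1}(D)$, and with that of $p'$ away from $x^{-1}(D)$. This also holds for degenerations. If $p''$ has trivial bundle, then $p$ and $p'$ have the same bundle.
\item The isomorphism and these identifications are $\TT$-equivariant, where $\TT$ acts on $p''$ through an automorphism of $\TT$.
\end{enumerate}
\end{Prop}

\begin{proof}
Addition of disjoint divisors is \'etale, which gives the first claim.

Consider first points without defect, $p'=\cF$ and $p''=\cB$. Over $\A^1\setminus(J_\eps(\cF)\cup D)$ both $\cF^\eps$ and $\cB$ are trivial on the fibers of $x$. So their trivializations along $\Sigma$ extend uniquely. Use them to glue $\cF^\eps$ over $\PP^1\setminus D$ to $\cB$ over $\A^1\setminus J_\eps(\cF)$. The result has the same boundary data as $\cF^\eps$. Hence it equals $\cE^\eps$ for a unique framed bundle $\cE=\cF\#\cB$, and $J_\eps(\cE)=J_\eps(\cF)+D$.

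Conversely, let $(\cE,D)$ be given. We recover $\cF^\eps$ by replacing $\cE^\eps$ with the trivial bundle near $D$, and $\cB$ by replacing it with the trivial bundle away from $D$. Both constructions work in families. They are $\TT$-equivariant, except that rescaling $y$ by $c$ also changes the frame along $\Sigma$ by $\eps(c)^{\pm1}$. This gives (3).

Now form $X_1$ and $X_2$ with $\overline{\Bun}$ in place of $\cU$. Both constructions apply verbatim to degenerations whose limits lie in these spaces, because the missing points lie over the jumping divisors, away from the region of gluing. They do not change the germs at the missing points. By Lemma~\ref{L:limit}, an arc with limit $((\cF,Z'),(\cB,Z''))$ corresponds to an arc with limit $(\cF\#\cB,Z'+Z'')$, and every arc in $X_2$ with generic point free of defect arises in this way. Given $D$, each of the two limits determines the other.

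So the closure of the graph of our isomorphism is proper and bijective over both spaces. It therefore induces an isomorphism of their normalizations, with properties (1)--(3).
\end{proof}

\subsection{Splitting off a defect}\label{SS:bubble}
Let $p\in\cU^a_G(S)$ have bundle $\cF$ and defect $Z=\sum b_z z$, and let $z$ be a point of $Z$. Choose coordinates with $x(z)\ne\infty$, a torus $T$, and an $\eps$ such that $\cF^\eps$ is trivial on the line $x=x(z)$. Apply Proposition~\ref{P:glue}, taking for $D$ the part of $J_\eps(p)$ at $x(z)$. Then $p''$ has trivial bundle, and its defect is the part of $Z$ on this line. Apply the proposition to $p''$, with $x$ and $y$ interchanged and $\eps=0$, to separate $z$ from the other points. Finally translate $z$ to the origin. We obtain a morphism $\Phi_z$ from an \'etale neighborhood of $p$ to $\cU^{b_z}_G(\A^2)$. It sends $p$ to the vertex, and it is the projection in a local product decomposition.

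Repeating this for all $z$, we get an isomorphism of germs
\begin{equation}\label{E:product}
X\simeq B\times\prod_z Y_z .
\end{equation}
Here $X$ is the germ of $\cU^a_G(S)$ at $p$, $B$ is the germ of $\Bun^{a-\deg Z}_G(S)$ at $\cF$, and $Y_z$ is the germ of $\cU^{b_z}_G(\A^2)$ at the vertex.

In particular the defects are integral cycles, and by gluing all pairs $(\cF,Z)$ occur. The normalization of an irreducible cone has one point over the vertex. So by \eqref{E:product} the map $\cU^a_G(S)\to\overline{\Bun}{}^a_G(S)$ is bijective, and from now on we write $p=(\cF,Z)$.

Let $X_z\subset X$ be the reduced locus where the defect contains $b_zz$. It is the fiber of $\Phi_z$ over the vertex.

\begin{Lem}\label{L:smooth}
For each $z$ let $\Phi_z:X\to Y_z$ be the projection in some product decomposition of $X$, with fiber $X_z$ over the vertex. Then $\Phi=(\Phi_z):X\to\prod Y_z$ is smooth.
\end{Lem}

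\begin{proof}
The map $\Phi_z$ identifies the Zariski cotangent space $T^*Y_z$ with the kernel of $T^*X\to T^*X_z$. In terms of \eqref{E:product} this kernel is the summand $T^*Y_z$. So $(\mathrm{pr}_B,\Phi)$ is an endomorphism of the germ \eqref{E:product} which is bijective on the cotangent space. It induces a surjective endomorphism of the completed local ring. This ring is noetherian, so the endomorphism is an automorphism.
\end{proof}

\subsection{The equivariant situation}\label{SS:equiv}
Let $\Gamma\subset\Gad\times\GL(2)$ be finite and let $p$ be $\Gamma$-fixed. Suppose that the stabilizer $\Gamma_z$ of a point $z$ of $Z$ lies in a torus. Choose the data in \ref{SS:bubble} so that $\Gamma_z\subset\TT$. Then $\Phi_z$ is $\Gamma_z$-equivariant, and $\Gamma_z$ acts on $\cU^{b_z}_G(\A^2)$ through $\TT$. By Proposition~\ref{P:glue}(2), its action on the framing there is conjugate to its action on the fiber of $\cF$ at $z$.

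Suppose that this holds for all $z$. Make the choices for one point in each orbit and transport them by $\Gamma$. Then $\Phi$ is $\Gamma$-equivariant and smooth near $p$. So it induces a smooth map of fixed loci, with target $\prod_i\cU^{b_i}_G(\A^2)^{\Gamma_i}$, the product over orbit representatives. Near $p$, the locus without defect is the preimage of the locus without defect.

Let $\cI^a(S)$ be the IC complex of the closure of $\Bun^a_G(S)^\Gamma$, extended by zero. For $\Gamma\subset\TT$ let $V(\Gamma,a)$ be the stalk of $\cI^a(\A^2)$ at the vertex.

Fix subgroups $\Gamma_1,\dots,\Gamma_r$, taken from a set of representatives of conjugacy classes, and positive integers $b_1,\dots,b_r$. Let $\cC$ be the smooth variety of tuples $(z_i)\in S^r$ which lie in distinct orbits and have stabilizers $\Gamma_i$. To such a tuple attach the cycle $\sum b_i[\Gamma z_i]$, and let $b$ be its degree. The invariant cycles of this type form $\cC/\fS$, for a finite group $\fS$ acting freely. So $\cU^a_G(S)^\Gamma$ is a finite disjoint union of strata $\Bun_G^{a-b}(S)^\Gamma\times\cC/\fS$.

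\begin{Cor}\label{C:const}
Suppose that the stabilizer of every point of $S$ lies in a torus.
\begin{enumerate}
\item On each connected component of $\Bun_G^{a-b}(S)^\Gamma\times\cC$, the pullbacks of the cohomology sheaves of $\cI^a(S)$ are constant. Their total fiber is $\bigotimes_iV(\Gamma'_i,b_i)$ for some finite subgroups $\Gamma_i'\subset\TT$.
\item Suppose that these $V(\Gamma_i',b_i)$ are even. Let $Y\subset\Bun_G^{a-b}(S)^\Gamma$ be a Tate subvariety. Let $\cC'\subset\cC$ be an $\fS$-stable subvariety such that $H^*_c(\cC')$ has only Hodge types $(j,j)$. Then $E(Y\times\cC'/\fS,K)$ is Tate for every direct summand $K$ of $\cI^a(S)$.
\end{enumerate}
\end{Cor}

\begin{proof}
(1) Construct $\Phi$ at a given point. When the points of the defect move, let the divisors $D$ used in \ref{SS:bubble} move with them. The disjointness conditions and the smoothness of $\Phi$ are open conditions. So a Zariski neighborhood of our point in $\Bun_G^{a-b}(S)^\Gamma\times\cC$ lifts to the fixed locus of the \'etale neighborhood on which $\Phi$ is defined and smooth. On this lift, $\Phi_{z_i}$ takes values in the translates of the vertex by $\Gamma_i$-fixed vectors. Since IC complexes commute with smooth pullback, the cohomology sheaves are Zariski locally constant, with the stated fiber. On a smooth connected variety this implies that they are constant.

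(2) We may assume that $Y$ is connected. By (1), the cohomology with compact support of each cohomology sheaf of $K$ has the form $H^*_c(Y)\otimes H^*_c(\cC',W)^{\fS}$. Here $W$ is constant of type $(j,j)$ on each component of $\cC'$. So the second factor has only types $(j,j)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:slice}}
The stabilizer of a nonzero point preserves a line, so it lies in a torus. Applying \ref{SS:equiv} to these stabilizers, and to the groups $\Gamma_L$ at the origin, we see that all $\nu_i$ are admissible.

By Lemma~\ref{L:smooth} and the argument of \ref{SS:equiv}, it remains to treat a defect at the origin. We must find a decomposition $X\simeq X_0\times Y_0$, with fiber $X_0$ over the vertex, whose projection to $Y_0$ is $\Gamma$-equivariant. Here $\Gamma$ acts on $Y_0$ through its action $\nu$ on the fiber $\cF_0$.

Start with any decomposition from \ref{SS:bubble}. It trivializes the fibers at the origin of the bundles of the points $p'\in X_0$. The action of $\Gamma$ on these fibers is then a cocycle $g(\gamma,p')\in\Gad$. It is holomorphic, since $X_0$ is normal and the locus of additional defects has codimension at least $2$.

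Let $\delta_t$ act by dilation on the second factor, and put $\gamma_t=\delta_t^{-1}\gamma\delta_t$. Let $\bar\gamma$ be the image of $\gamma$ in $\GL(2)$. We claim that
\begin{equation}\label{E:bubble}
\lim_{t\to0}\gamma_t(p',\cB)=\big(\gamma p',\,g(\gamma,p')\bar\gamma\cB\big)
\end{equation}
whenever $p'$ has no additional defect and $\cB\in\Bun^{b_0}_G(\A^2)$.

This is clear for the first coordinate. For the second, note that the degeneration $\delta_t\cB$ is the pullback of $\cB$ under $(x_1,x_2,t)\mapsto[x_1:x_2:t]$. Let $\cB_t$ be the second coordinate of $\gamma(p',\delta_t\cB)$. It is a degeneration with limit the vertex. By Proposition~\ref{P:glue}(2), its germ at $(0,0)$ is the pullback of $\bar\gamma\cB$. Blow up $(0,0)$ in $\PP^2\times\Delta$. Then $\cB_t$ extends to a bundle which is $\bar\gamma\cB$ on the exceptional plane and is trivial on the proper transform of $\PP^2\times0$. The same threefold is the blowup along $\ell_\infty\times0$ of a copy of $\PP^2\times\Delta$ with coordinates $x_1/t,x_2/t$, and this proper transform is its exceptional divisor. So the bundle descends. Thus $\delta_t^{-1}\cB_t$ tends to $\bar\gamma\cB$, with the framing changed by the identification of the fibers at the origin. This proves \eqref{E:bubble}.

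Let $h$ be a function on $Y_0$ of weight $n$, and expand $\gamma^*h=\sum_m h_m$ by weights. By \eqref{E:bubble}, $\sum t^{m-n}h_m$ has a limit on a dense set, so $h_m=0$ for $m<n$. Hence the $\gamma_t$ define a holomorphic action of $\Gamma$ on the germ of $X\times\CC$ at $(p,0)$. Average the vector field $\partial_t$ over $\Gamma$. The result is tangent to $p\times\CC$ and to $X_0\times\CC$. Its flow conjugates the action $\gamma_0$ to $\gamma_t$ for small $t$, and hence to the original action. Finally, a holomorphic cocycle of a finite group is cohomologous, near a fixed point, to its value at that point. So $\gamma_0$ is conjugate to the product action defined by $\nu$. \qed

\section{The case of diagonal $\Gamma$}\label{S:diag}

In this section $\Gamma$ is an arbitrary finite subgroup of $\TT$, and $S=\A^2$. The configuration spaces $\cC$ are then complements of arrangements of linear subspaces, so $H^*_c(\cC)$ has only types $(j,j)$.

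\subsection{Maps to the affine flag variety}\label{SS:lift}
Let $I\subset G((x))$ be the Iwahori subgroup, and put $\Fl=G((x))/I$ and $\Gr=G((x))/G[[x]]$. The group $\Gamma$ acts on these spaces and on $\PP^1_y$. A map from $\PP^1_y$ is \emph{based} if it sends $\infty$ to the unit coset. Framed bundles with no jumping line other than $x=0$ are the same as based maps to $\Gr$; compare \cite[\S5]{BF}.

Let $N(\Gamma)$ be the space of equivariant based maps $f:\PP^1\to\Fl$. For a minimal parahoric subgroup $P_i\supsetneq I$, pull back the $\PP^1$-bundle $\Fl\to G((x))/P_i$ along $f$. We get a ruled surface $R_i(f)$, with a section defined by $f$. Let $n_i(f)$ be the self-intersection of this section.

Let $P\supset I$ be a parahoric subgroup with reductive quotient $L$, and let $\bar f$ be an equivariant based map to $G((x))/P$. It defines an $L$-bundle on $\PP^1$. Consider its Harder--Narasimhan reduction, to a standard parabolic $Q$. The value of this reduction at $\infty$ is a $\Gamma$-fixed point of $L/Q$. Write it as $nwQ$, where $w$ is a shortest coset representative and $n$ lies in the unipotent group $U_w$ which parametrizes the Bruhat cell. Then $n$ lies in the affine space $U_w^\Gamma$.

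The Levi bundle of this reduction has trivial adjoint bundle. So there is a unique lift $f'$ of $\bar f$ to $\Fl$ which refines the reduction, is constant in the Levi direction, and has $f'(\infty)=nwI$. It is equivariant. It satisfies $n_j(f')\le0$ for the simple roots of $L$, with equality exactly for those of the Levi of $Q$. Conversely, these conditions characterize the Harder--Narasimhan reduction.

Replacing $f'$ by $(nw)^{-1}f'$, we conclude that the space of maps $\bar f$ is a disjoint union of pieces
\begin{equation}\label{E:pieces}
U_w^\Gamma\times\big(\text{a connected component of }N(w^{-1}\Gamma w)\big).
\end{equation}

\begin{Lem}\label{L:flag}
Every connected component of $N(\Gamma)$ is Tate.
\end{Lem}

\begin{proof}
We use induction on the degree with respect to an ample line bundle on $\Fl$, for all $\Gamma$ at once.

The numbers $n_i$ satisfy a linear relation with positive coefficients, namely those of the imaginary root. Suppose that none of them is positive. Then all vanish. The bundle on the line $x=0$ then has a Borel reduction of degree $0$, so it is trivial. Thus there are no jumping lines, and $f$ is constant.

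So let $n_i>0$ on our component. Project to $G((x))/P_i$ and let $f'$ be the lift constructed in \ref{SS:lift}. Both $f$ and $f'$ are sections of $R_i(f)$, and $n_i(f')\le0<n_i(f)$. So $f'$ has smaller degree. By induction, the pieces \eqref{E:pieces} which occur are Tate.

Over such a piece, the complement of $f'$ in $R_i(f')$ is a torsor under an equivariant line bundle of nonnegative degree. Zariski locally on the piece, this line bundle is independent of $f'$, and the torsor has an equivariant section. If the base point is not on $f'$, we choose this section through it. So the equivariant based sections $f$ with given $n_i$ form a Zariski locally trivial fibration with connected structure group.

A point of the fiber is a rational function of $y$ which transforms by a given character of $\Gamma$. If nonzero, it has the form $y^jA(y^m)/B(y^m)$. Here $m$ is the order of the action of $\Gamma$ on $y$, the polynomials $A,B$ are coprime with nonzero constant terms, and $B$ is monic. The value of $n_i$ and the condition at $\infty$ depend only on $j$, $\deg A$ and $\deg B$. The pairs $(A,B)$ of given degrees form a connected variety. It is Tate by induction on the degrees: stratify all pairs by the degree of the greatest common divisor. So the fiber is Tate, and the lemma follows.
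\end{proof}

\begin{Prop}\label{P:open}
For finite $\Gamma\subset\TT$ the variety $\Bun^a_G(\A^2)^\Gamma$ is Tate.
\end{Prop}

\begin{proof}
By Lemma~\ref{L:flag} and \eqref{E:pieces}, each component of the space of equivariant based maps to $\Gr$ is Tate.

Stratify $\Bun^a_G(\A^2)^\Gamma$ by the type of the invariant divisor $J_0$. Apply Proposition~\ref{P:glue} with $\eps=0$ and translate the jumping lines to $x=0$. A connected component of a stratum takes the form $(\cC\times\prod F_i)/\fS$. Here $\cC$ is a configuration space of $\A^1$, and each $F_i$ is a component of the space of based maps to $\Gr$ which are equivariant for a subgroup of $\Gamma$. The finite group $\fS$ permutes the factors and acts on them by elements of $\Gamma$. The latter lie in the connected group $\TT$, so they act trivially on cohomology. Hence the Hodge-graded trace of an element of $\fS$ on $H^*_c(\prod F_i)$ is a product of polynomials $E(F_i)(u^m,v^m)$, one for each cycle of length $m$. This product is Tate, and averaging over $\fS$ finishes the proof.
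\end{proof}

\begin{Prop}\label{P:diag}
For finite $\Gamma\subset\TT$ and all $a$, the stalk $V(\Gamma,a)$ is even.
\end{Prop}

\begin{proof}
We use induction on $a$, for all $\Gamma$ at once. The case $a=0$ is trivial. Let $a>0$, let $M$ be a component of $\Bun^a_G(\A^2)^\Gamma$ of dimension $d$, and let $V$ be the stalk of $\IC(\overline M)$ at the vertex. By \ref{SS:hodge}a), $V^i$ is pure of weight $i$. Put $P(u,v)=\sum(-1)^{r+s}h^{r,s}(V)u^rv^s$. Verdier duality gives
$$
E(\overline M,\IC)=(uv)^dP(u^{-1},v^{-1}).
$$

Let $j=\dim(\A^2)^\Gamma$. The translates of the vertex form a stratum $\A^j$, which contributes $(uv)^jP(u,v)$. On any other stratum all the multiplicities $b_i$ are less than $a$. So its contribution is Tate, by induction, Proposition~\ref{P:open} and Corollary~\ref{C:const}. Therefore
$$
(uv)^dP(u^{-1},v^{-1})-(uv)^jP(u,v)
$$
is Tate.

The support condition gives $V^i=0$ for $i\ge d-j$. So the monomials of the first term have total degree $>d+j$, and those of the second have total degree $<d+j$. Hence $P$ is Tate, and by purity $V$ is even.
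\end{proof}

\section{Equivariant rational curves in flag varieties}\label{S:curves}

\begin{Thm}\label{T:curves}
Let $\Gamma\subset\PGL(2)$ be finite, let $H$ be a connected reductive group with a parabolic subgroup $P$, and let $\rho:\Gamma\to H$ be a homomorphism. Then every connected component of the space of $\Gamma$-equivariant maps $\PP^1\to H/P$ is Tate.
\end{Thm}

\subsection{Parahoric bundles}\label{SS:parahoric}
Fix a Borel subgroup $B=TN$ of $H$, and let $W$ be the Weyl group. Parabolic subgroups will be standard. Put $X=\PP^1/\Gamma$; it is again a projective line. For each branch point $x\in X$ choose a cocharacter $\xi_x$ of $T$, and let $D_x\subset\PP^1$ be the reduced fiber. The $T$-bundle $\cO(\sum\xi_xD_x)$ induces an equivariant $H$-bundle. Let $\cH$ be the fiberwise identity component of its group scheme of equivariant automorphisms. This is a parahoric group scheme on $X$ with generic fiber $H$; see \cite{BS}.

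The stack $\cX$ of $\cH$-torsors is smooth. It is a finite \'etale cover of the stack of equivariant $H$-bundles with the given local types. A torsor with Iwahori level structures is an $H$-bundle on $X$ with flags at the branch points, whence $\pi_0(\cX)=\pi_1(H)$.

For $P=LU$ let $\cY_P$ be the stack of $\cH$-torsors with an invariant $P$-reduction of the associated equivariant bundle. Passing to the Levi quotient gives a diagram
$$
\cX\xleftarrow{\ \alpha\ }\cY_P\xrightarrow{\ \beta\ }\cX_P .
$$
Here $\cX_P$ is a finite disjoint union of stacks of the same kind as $\cX$, for the group $L$ and for $W$-translates of the $\xi_x$. The map $\beta$ is smooth, of finite type, and has connected fibers. The map $\alpha$ is representable, and is of finite type on each connected component.

Call a torsor \emph{semistable} if the associated bundle on $\PP^1$ is. Its adjoint bundle is then trivial, so it is rigid and defines an open point of $\cX$. Hence each component of $\cX$ has at most one semistable point. Any other torsor has a Harder--Narasimhan reduction to some $P\ne H$. This reduction is invariant, and the associated bundle of nilradicals has $H^1=0$. So the torsor is determined by a semistable point of $\cX_P$. In particular the points of $\cX$ are locally closed, and a substack of finite type has only finitely many. We regard points as substacks.

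\subsection{Eisenstein functions}
Spread everything out over a finitely generated subring $R\subset\CC$, to be enlarged when necessary. Let $\FF$ range over the finite fields which are $R$-algebras, and put $q=\#\FF$. A \emph{function} on a stack will mean a collection of functions on its $\FF$-points, for all such $\FF$. Integrals and direct images are sums weighted by the inverse orders of automorphism groups. Put
$$
\Eis_P=\alpha_!\beta^*,\qquad\CT_P=\beta_!\alpha^* .
$$
These operators are adjoint, and they are transitive in $P$.

We call a function on $\cX$ \emph{Eisenstein} if on every open substack of finite type it equals, for large enough $R$, a finite $\QQ(q)$-linear combination of the functions $\Eis_P(1_c)$. Here $c$ runs over the connected components of $\cX_P$, the case $P=H$ is allowed, and the coefficients are independent of $\FF$.

\begin{Lem}\label{L:ct}
\begin{enumerate}
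\item If $f$ is an Eisenstein function on one component of $\cX_P$, then $\Eis_Pf$ is Eisenstein.
\item If $f$ is an Eisenstein function on $\cX$, then $\CT_Qf$ is Eisenstein for every $Q$.
\end{enumerate}
\end{Lem}

\begin{proof}
In both cases, the restriction of the result to a substack of finite type depends only on the restriction of $f$ to a substack of finite type. So (1) follows from transitivity, and in (2) we may take $f=\Eis_P\phi$ with $\phi=1_c$.

Let $F=\FF(X)$, let $\A_F$ be its ring of adeles, and let $K\subset H(\A_F)$ be the group of integral points of $\cH$. By Lang's theorem and the Hasse principle for split groups, $\cX_P(\FF)$ is the set $U(\A_F)L(F)\backslash H(\A_F)/K$. Since $\operatorname{Pic}X=\ZZ$, the Iwasawa decomposition gives
$$
\cX_B(\FF)=X_*(T)\times\prod_xW/W_x,
$$
where $W_x$ is the Weyl group of the parahoric at $x$. This set is independent of $\FF$.

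A function on $\cX_P(\FF)$ is constant on connected components if and only if it is left invariant under $N(\A_F)$. Indeed, it is then invariant under all the adelic root subgroups of $L$, so it depends only on the local types and on the class in $\pi_1(L)$. Such a function can be viewed as a function on $\cX_B(\FF)$.

Now use the Bruhat decomposition of $P(F)\backslash H(F)$ with respect to $Q$, and unfold as in \cite[II.1.7]{MW}. Up to a locally constant power of $q$ we get
\begin{gather*}
\CT_Q\Eis_P\phi=\sum_w\Eis^{L_Q}_{L_Q\cap w^{-1}Pw}(M_w\phi),\\
M_w\phi(g)=\int_{(N\cap w^{-1}N^-w)(\A_F)}\phi(wng)\,dn .
\end{gather*}
The sum is over the shortest representatives of $W_P\backslash W/W_Q$. We have used that $U_Q\cap w^{-1}Pw=U_Q\cap w^{-1}Nw$ for such $w$, and that $\phi$ is $N(\A_F)$-invariant. The function $M_w\phi$ is invariant under $N(\A_F)$ and under $(L_Q\cap w^{-1}Pw)(F)$. So it is constant on components.

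We claim that its values lie in $\QQ(q)$, independently of $\FF$. The operator $M_w$ is a composite of rank one operators, and each of these is a product of local ones. At the branch points, the local matrix entries are Laurent polynomials in $q$, by the formulas for Iwahori-fixed vectors \cite[Theorem 3.4]{Ca}. At another place $x$ the local factor is the reflection composed with
$$
\frac{1-q^{-\deg x}\tau^{\deg x}}{1-\tau^{\deg x}},
$$
where $\tau$ is the normalized shift by the coroot \cite[Theorem 3.1]{Ca}. The product of these factors is a ratio of two zeta functions of a punctured projective line. Thus all matrix entries of $M_w$ on $\cX_B(\FF)$ are Laurent polynomials in $q$.

Apart from $w$ and a bounded shift, $M_w$ changes the degree by an element of the cone spanned by the positive coroots made negative by $w^{-1}$. These belong to the unipotent radical of $P$, while the $P$-degree is fixed on the support of $\phi$. So each value of $M_w\phi$ is a finite sum of matrix entries. This proves the claim.

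Finally, over a substack of finite type in $\cX_Q$ only finitely many components contribute, because the pairs of reductions being counted form a stack of finite type.
\end{proof}

\begin{Lem}\label{L:trunc}
Let $f$ be an Eisenstein function and let $\cO$ be a point of $\cX$. Then $f1_\cO$ is Eisenstein, and $\int_\cO f\in\QQ(q)$.
\end{Lem}

\begin{proof}
We use induction on the semisimple rank of $H$.

Let $\cO$ be unstable, and let $\cO'\subset\cX_P$ be the corresponding semistable point. Then $\alpha$ identifies $\beta^{-1}(\cO')$ with $\cO$. The fibers of $\beta$ over $\cO'$ are classifying stacks of connected unipotent groups, of some dimension $h$. Hence
$$
f1_\cO=q^h\Eis_P(1_{\cO'}\CT_Pf),\qquad\int_\cO f=\int_{\cO'}\CT_Pf .
$$
Both assertions follow from Lemma~\ref{L:ct} and the induction hypothesis.

Let $\cO$ be the semistable point of a component $c$. Then $f1_\cO$ is $f1_c$ minus the sum of $f1_{\cO_1}$ over the unstable points $\cO_1$ of $c$. This sum is finite on every substack of finite type. So $f1_\cO$ is Eisenstein, and in particular so is $1_\cO$.

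For the integral we may take $f=\Eis_P(1_{c'})$. If $P\ne H$, then $\int_\cO f=\int_{c'}\CT_P1_\cO$. The integrand is Eisenstein and is supported on finitely many points of $c'$, so the induction hypothesis applies. If $P=H$, write $\cO=BZ$. Then $\int_\cO1$ is the average of $1/\#Z^\circ_a(\FF)$ over the forms $Z^\circ_a$ of $Z^\circ$ twisted by $a\in\pi_0(Z)$. For large $R$ this is a rational function of $q$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:curves}}
Choose the $\xi_x$ to match the local types of the constant bundle defined by $\rho$. This bundle then lifts to a semistable point $\cO=BZ$ of $\cX$, where $Z$ has finite index in the centralizer of $\rho$. The fiber of $\alpha$ over it is the space of equivariant maps $\PP^1\to H/P$.

Let $M$ be the part of this fiber which lies over a component $c$ of $\cX_P$. The stack $M/Z$ is open in the irreducible stack $\beta^{-1}(c)$. So $Z$ permutes the components of $M$ transitively, and it suffices to show that $E(M)$ is Tate.

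We may assume that $\Gamma\subset\mathrm{PSU}(2)$. Then $\Gamma$ commutes with the antipodal map $\iota(z)=-1/\bar z$. Let $Z_c$ be a maximal compact subgroup of $Z$. Choose a compact form of $H$ which contains $\rho(\Gamma)Z_c$, and let $\sigma$ be the conjugation with respect to it. It maps the variety $H/P$ of parabolic subgroups antiregularly onto the variety $H/P'$ of parabolic subgroups of the opposite type.

The map $f\mapsto\sigma\circ f\circ\iota$ is an antiregular isomorphism between the spaces of equivariant maps to $H/P$ and to $H/P'$. It commutes with $Z_c$. So the image $M'$ of $M$ is a union of components permuted transitively by $Z$. It is therefore the part lying over a single component $c'$ of $\cX_{P'}$.

Put $A=\pi_0(Z)=\pi_0(Z_c)$. For $a\in A$ define $E(M;a)$ like $E(M)$, with the traces of $a$ in place of the Hodge numbers. Our isomorphism interchanges the Hodge types $(r,s)$ and $(s,r)$, and so does complex conjugation of the coefficients. Hence
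\begin{equation}\label{E:conj}
E(M';a)=\overline{E(M;a)},
\end{equation}
where the bar conjugates the coefficients and fixes $u$ and $v$.

Embed $Z\subset\GL(n)$ and put $Y=(M\times M'\times\GL(n))/Z$. Then
$$
\frac{\#Y(\FF)}{\#\GL(n,\FF)}=\int_\cO\Eis_P(1_c)\Eis_{P'}(1_{c'})=\int_{c'}\CT_{P'}\big(1_\cO\Eis_P(1_c)\big).
$$
The last integrand has finite support, so this lies in $\QQ(q)$ by Lemmas~\ref{L:ct} and~\ref{L:trunc}. A rational function with integer values at infinitely many integers is a polynomial. Katz's theorem \cite{Katz} says that if the point counts of a spreading out are given by one polynomial in $q$, then $E$ is the same polynomial in $uv$. So $E(Y)$ is Tate.

On the other hand, $(M\times M'\times\GL(n))/Z^\circ$ is a fibration over $\GL(n)/Z^\circ$ with connected structure group. Its Leray spectral sequence and \eqref{E:conj} give
\begin{equation}\label{E:squares}
E(Y)=\frac1{\#A}\sum_{a\in A}g_a(uv)\,E(M;a)\,\overline{E(M;a)},
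\end{equation}
where $g_a(uv)=E(\GL(n)/Z^\circ;a)$. Each $g_a$ is indeed a polynomial in $uv$, since $H^*(\GL(n)/Z^\circ)$ embeds into the cohomology of the quotient of $\GL(n)$ by a torus. It has real coefficients, and it is monic because $\GL(n)/Z^\circ$ is connected.

Write $E(M;a)=\sum_{r\in\ZZ}u^rm_{r,a}(uv)$. Let $r$ be the largest index for which some $m_{r,a}\ne0$. At a large real value $q$ of $uv$, the coefficient of $u^{2r}$ in \eqref{E:squares} is
$$
\frac1{\#A}\sum_{a\in A}g_a(q)\,|m_{r,a}(q)|^2>0 .
$$
Since $E(Y)$ is Tate, $r=0$. The same argument applies to the smallest index. So every $E(M;a)$ is Tate, and we take $a=1$. \qed

\section{The general case}\label{S:general}

We return to a finite group $\Gamma\subset\GL(2)$ and an admissible $\mu$. Let $C\simeq\PP^1$ be the exceptional curve of $\hA^2$, and let $\Gm$ act by dilations. Every point of $\hA^2$ determines a line through the origin. So all stabilizers lie in tori, and Corollary~\ref{C:const} applies.

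\begin{Lem}\label{L:fixed}
The variety $\Bun^a_G(\hA^2)^{\Gamma\times\Gm}$ is Tate.
\end{Lem}

\begin{proof}
A $\Gm$-fixed framed bundle is equivariant, with trivial action along $\ell_\infty$. The complement of $C$ in $\mathbf S$ is contracted onto $\ell_\infty$, so the framing extends uniquely to an invariant trivialization there. The bundle is thus given by a family, parametrized by $C$, of points of the affine Grassmannian which are fixed by loop rotation. These points form a disjoint union of flag varieties $G/P_\xi$; see \cite[\S2]{BF}. Conversely, each such family gives a fixed framed bundle. So our variety is a union of components of spaces of $\Gamma$-equivariant maps $C\to G/P_\xi$.

Let $\Gamma_0\subset\Gamma$ be the subgroup of scalars, and let $H$ be the identity component of the centralizer of $\mu(\Gamma_0)$. Each element of $\Gamma$ lies in some $\Gamma_L$, and $\Gamma_L\supset\Gamma_0$. So admissibility gives $\mu(\Gamma)\subset H$. An equivariant map takes values in $(G/P_\xi)^{\Gamma_0}$, which is a disjoint union of flag varieties of $H$. It remains to apply Theorem~\ref{T:curves} to $\Gamma/\Gamma_0\subset\PGL(2)$ and the adjoint group of $H$.
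\end{proof}

\begin{Prop}\label{P:blowup}
The cohomology $H^*_c\big(\cU^a_G(\hA^2),\cI^a(\hA^2)\big)$ is even.
\end{Prop}

\begin{proof}
Write $\cI=\cI^a(\hA^2)$. Its direct image under the proper map to $\cU^{\kappa a}_{\SL(N)}(\A^2)$ given by \eqref{E:pi} is pure and $\Gm$-equivariant. By \ref{SS:hodge}a), the cohomology in degree $i$ is pure of weight $i$. Let $h^{r,s}$ be its Hodge numbers.

The points of $\cU^a_G(\hA^2)$ fixed by $\Gamma\times\Gm$ are the pairs $(\cF,Z)$ with $\cF$ fixed and $Z$ an invariant cycle on $C$. They form the strata
$$
\Bun_G^{a-b}(\hA^2)^{\Gamma\times\Gm}\times\cC'/\fS,\qquad\cC'=\cC\cap C^r .
$$
The variety $\cC'$ is cut out in $(\PP^1)^r$ by conditions $z_i=\gamma z_j$ and $z_i\ne\gamma z_j$. Any system of such equalities defines a disjoint union of powers of $\PP^1$. So $H^*_c(\cC')$ has only types $(j,j)$.

By Lemma~\ref{L:fixed}, Proposition~\ref{P:diag} and Corollary~\ref{C:const}, each stratum makes a Tate contribution. Now \ref{SS:hodge}b) shows that
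$$
E\big(\cU^a_G(\hA^2),\cI\big)\Big|_{v=u^{-1}}=\sum_{m\in\ZZ}(-u)^m\sum_{r-s=m}h^{r,s}
$$
is independent of $u$. Hence $h^{r,s}=0$ for $r\ne s$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:main}}
Pullback identifies $\Bun^a_G(\A^2)$ with the open subset of $\Bun^a_G(\hA^2)$ formed by the bundles which are trivial on $C$. So the closure $\widehat M$ of $M$ in $\cU^a_G(\hA^2)$ is an irreducible component of the support of $\cI^a(\hA^2)$. By Proposition~\ref{P:blowup}, $\IH^*_c(\widehat M)$ is even.

The map \eqref{E:pi} takes $\widehat M$ properly and birationally onto the closure of $M$ in $\cU^{\kappa a}_{\SL(N)}(\A^2)$, and $\overline M$ is finite and bijective over this closure. By the decomposition theorem, $\IH^*_c(\overline M)$ is a direct summand of $\IH^*_c(\widehat M)$. By duality $\IH^*(\overline M)$ is even. By \ref{SS:hodge}a) it is the stalk at the vertex.

This holds for all $\Gamma$, all admissible $\mu$ and all $a$. At any other point, Theorem~\ref{T:slice} gives an isomorphism of germs, and hence a common \'etale neighborhood by Artin approximation. So the stalk of $\IC(\overline M)$ there is a direct summand of a tensor product of vertex stalks for the admissible homomorphisms $\nu_i$. It is therefore even. \qed

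\end{document}
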